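# Mutual stationarity with mixed cofinalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relative to infinitely many supercompact cardinals, it is consistent that for every $m<\omega$, every sequence of stationary sets $S_n\subseteq\omega_n\cap\mathrm{cof}(\le\omega_m)$, $n>m$, is mutually stationary. This answers Baumgartner's question on cofinalities of elementary substructures of $\aleph_\omega$, for all bounded patterns in one model. The result extends to arbitrary countable sets of regular cardinals. We also determine which subsets of $\omega$ can carry a scale of length $\aleph_{\omega+2}$.

## 1. Introduction

Write $\chi_N(\nu)=\sup(N\cap\nu)$. Let $K$ be a countable set of regular uncountable cardinals. A sequence $\langle S_\nu:\nu\in K\rangle$ with $S_\nu\subseteq\nu$ is *mutually stationary* [6] if every expansion of $(H_\theta,\in)$ in a countable language has an elementary substructure $N\supseteq K$ with $\chi_N(\nu)\in S_\nu$ for all $\nu\in K$. Here $\theta>\sup K$ is regular. By the usual Skolem hull argument, the choice of $\theta$ does not matter.

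Baumgartner asked the following (see [2, 10]).

> Let $f:\omega\setminus(m+1)\to m+1$. Does every structure on $\aleph_\omega$ in a countable language have an elementary substructure $N$ with $\mathrm{cf}(\chi_N(\omega_n))=\omega_{f(n)}$ for all $n>m$?

In other words, are the sets $\omega_n\cap\mathrm{cof}(\omega_{f(n)})$ mutually stationary?

### Previous results

- The answer is positive in ZFC for eventually constant $f$ [2]. Other patterns have large cardinal strength; see Adolf, Cox and Welch [1].
- Liu [9] proved consistency for two-valued $f$ in which occurrences of one value are at least four apart.
- Liu and Shelah [10] treated patterns that are constant on the pcf generators, and patterns whose exceptional coordinates are not adjacent.
- Foreman and Magidor [6] proved that stationary sets of cofinality $\omega$ are always mutually stationary. They showed that in $L$ this fails for each fixed uncountable cofinality.
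- Ben-Neria [3] obtained, from infinitely many supercompact cardinals, a model in which every sequence of stationary sets $S_n\subseteq\omega_n$ of **one fixed cofinality** is mutually stationary. A version with varying cofinalities that omits infinitely many $\omega_n$ has been attributed to Shelah.

To my knowledge, the consistency of a positive answer for all $f$ was open.

### New results

**Theorem A.**

1. If there are infinitely many supercompact cardinals, then the following holds in a forcing extension. For every $m<\omega$, every sequence $\langle S_n:m<n<\omega\rangle$ of stationary sets $S_n\subseteq\omega_n\cap\mathrm{cof}(\le\omega_m)$ is mutually stationary.
2. Relative to a proper class of supercompact cardinals, the following is consistent with GCH. Let $K$ be any countable set of regular uncountable cardinals, and let $S_\nu\subseteq\nu$ be stationary for $\nu\in K$. If only finitely many cofinalities occur in $\bigcup_\nu S_\nu$, all below $\min K$, then the sequence is mutually stationary.

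Part 1 answers Baumgartner's question positively for all $f$ simultaneously. Unbounded cofinalities are a different problem, which we do not address: one mutually stationary sequence on the $\omega_n$ with unbounded cofinalities would make $\aleph_\omega$ Jónsson.

The pcf approach of [10] raises the question of which patterns the generators themselves can have.

**Theorem B.** Assume GCH and let $\kappa$ be supercompact. Let $2\le m<\omega$, and let $w:\omega\to\{1,\dots,m\}$ contain the consecutive word $1,2,\dots,m$ infinitely often. In a forcing extension, $\aleph_\omega$ is a strong limit, $2^{\aleph_\omega}=\aleph_{\omega+m}$, and
$$\mathrm{tcf}\Big(\prod_{w(n)=t}\aleph_n\big/\mathrm{finite}\Big)=\aleph_{\omega+t}\qquad(1\le t\le m).$$

For $m=2$ this is a complete answer. By Shelah's pcf theory [12], if $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}=\aleph_{\omega+2}$, then $\omega$ splits into two infinite sets with true cofinalities $\aleph_{\omega+1}$ and $\aleph_{\omega+2}$. Theorem B realizes every partition into two infinite sets, such as the evens and the odds. The earlier constructions known to me, including Magidor's [11] and Gitik's [7, §5], give particular configurations.

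### The method

Our constructions have a parallel in Gitik's *No bound for the first fixed point* [7]. There one critical point serves a whole *level*, that is, an interval of cardinals. The length of the level is a parameter supplied from outside it. In §5 of that paper, so are the cofinalities of the submodels placed on the level. Configurations on a level can be exchanged when they have the same type.

Theorem B uses the idea of prescribing the cofinalities of submodels, though not Gitik's forcing. His parameters come from the preceding Prikry point, while ours come from the pattern to be realized.

For Theorem A we cut $K$ into levels of varying length, chosen so that all their top cardinals request the same cofinality. We realize the pattern on an entire level by a single object, and fix its type over the lower levels using a generic ultrafilter. This last step adapts Ben-Neria's end-extension argument [3]. That argument needs a fixed cofinality, but now needs it only at the tops of the levels.

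For Theorem B we build a submodel with the cofinalities requested on one level and turn it into the ultrapower by a normal measure.

Throughout, "$\mu$-closed" means that decreasing sequences of length less than $\mu$ have lower bounds. Stronger conditions are smaller.

## 2. Mutual stationarity from generic compactness

For a regular uncountable $\mu$, consider the following principle.

> $(*)_\mu$: Suppose that $\mathcal A\subseteq\mathcal P(\Omega)$ is nonempty and that any at most $\mu$ members of $\mathcal A$ have a common point. Then there are a $\mu$-closed poset $R$ and an $R$-name $\dot U$ for an ultrafilter of $\mathcal P(\Omega)^V$ that contains $\mathcal A$ and is closed under intersections of ground model families of size at most $\mu$.

**Theorem 2.1.** Let $\rho$ be an infinite cardinal. Let $K$ be a countable set of regular cardinals above $\rho$, closed under cardinal successor. Assume that $\gamma^{<\gamma}=\gamma$ and $(*)_\gamma$ hold for all $\gamma\in K$. For $\nu\in K$ let $S_\nu\subseteq\nu\cap\mathrm{cof}(\tau_\nu)$ be stationary, where $\tau_\nu\le\rho$ and $\{\tau_\nu:\nu\in K\}$ is finite. Then $\langle S_\nu:\nu\in K\rangle$ is mutually stationary.

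Fix these data for the rest of the section. Let $\mathfrak A$ denote an expansion of a sufficiently large $(H_\theta,\in)$ in a countable language, including a well-order.

We use the following standard fact. If $N\prec\mathfrak A$ and $\mu\in N$ is an infinite cardinal, then
$$N[\mu]=\{h(a):h\in N\text{ is a function on }\mu^{<\omega},\ a\in\mu^{<\omega}\}$$
is elementary in $\mathfrak A$ and contains $N\cup\mu$. Moreover,
$$\chi_{N[\mu]}(\nu)=\chi_N(\nu)\quad\text{for regular }\nu\in N\text{ above }\mu,\tag{1}$$
because $\sup(\mathrm{ran}(h)\cap\nu)\in N\cap\nu$ for each such $h$.

### One level

A *level* consists of a cardinal $g=\gamma^+$ with $\gamma\in K$, and a possibly empty set $L\subseteq K\cap g$ such that $\langle S_\nu:\nu\in L\rangle$ is mutually stationary. Put $\tau=\tau_g$.

A *datum* for the level is a pair $d=(b,c)$, where $b:\rho\to\gamma$, the function $c:\tau\to g$ is strictly increasing, and
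$$\delta_\nu(d):=\sup(\mathrm{ran}(b)\cap\nu)\in S_\nu\quad(\nu\in L),\qquad \delta_g(d):=\sup\mathrm{ran}(c)\in S_g.$$

Let $\Omega$ be the set of data. Put $Z=\gamma^{<\omega}\times g^{<\tau}$, and let $\mathcal F$ be the set of all functions $Z\to g$. A datum $d=(b,c)$ *respects* $F\in\mathcal F$ if, for all $u\in\rho^{<\omega}$, $i<\tau$ and $\nu\in L\cup\{g\}$,
$$F(b\circ u,c{\restriction}i)<\nu\ \Longrightarrow\ F(b\circ u,c{\restriction}i)<\delta_\nu(d).$$
Let $A_F\subseteq\Omega$ be the set of data that respect $F$.

**Lemma 2.2.** Let $\mu$ be a cardinal with $\rho\le\mu<\min(L\cup\{g\})$. Any at most $\mu$ of the sets $A_F$ have a common point.

*Proof.* Let $\vec F=\langle F_\xi:\xi<\mu\rangle$ be given. For $\alpha<g$ the set
$$B_\alpha=\{F_\xi(a,s):\xi<\mu,\ a\in\gamma^{<\omega},\ s\in\alpha^{<\tau}\}$$
has size at most $\gamma^{<\gamma}=\gamma$. So there is $\delta\in S_g$ with $B_\alpha\subseteq\delta$ for all $\alpha<\delta$. Let $c:\tau\to\delta$ be increasing and cofinal. Every $c{\restriction}i$ with $i<\tau$ is bounded in $\delta$. Hence the requirement at $g$ holds for any choice of $b$.

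By mutual stationarity on $L$, choose $N\prec\mathfrak A$ with $L\cup\{\mu,c,\vec F\}\subseteq N$ and $\chi_N(\nu)\in S_\nu$ for $\nu\in L$. By (1), $N'=N[\mu]$ has the same suprema on $L$. It contains every $F_\xi$ and every $c{\restriction}i$.

These countably many suprema have cofinality at most $\rho$. So there is $b:\rho\to N'\cap\gamma$ such that $\mathrm{ran}(b)\cap\nu$ is cofinal in $N'\cap\nu$ for each $\nu\in L$. Then $(b,c)$ is a datum. All values $F_\xi(b\circ u,c{\restriction}i)$ lie in $N'$, which gives the requirements on $L$. ∎

For $N\prec\mathfrak A$ and $d=(b,c)\in\Omega$, put
$$N[d]=\{h(b\circ u,c{\restriction}i):h\in N\text{ is a function on }Z,\ u\in\rho^{<\omega},\ i<\tau\}.$$

A *$({<}\mu)$-cover* of $N$ is a $\subseteq$-increasing sequence $y=\langle y_i:i<\tau\rangle$ such that $N\subseteq\bigcup_i y_i$ and, for all $i<\tau$, we have $|y_i|<\mu$ and $y{\restriction}i\in N$.

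**Lemma 2.3.** Suppose that $N\prec\mathfrak A$, $|N|=\rho$, and $(\rho+1)\cup L\cup\{\gamma,g\}\subseteq N$. Suppose that $N$ has a $({<}g)$-cover and that $d$ respects every $F\in\mathcal F\cap N$. Then:

1. $N\subseteq N[d]\prec\mathfrak A$ and $|N[d]|=\rho$;
2. $\chi_{N[d]}(\nu)=\delta_\nu(d)$ for $\nu\in L\cup\{g\}$;
3. $N[d]$ has a $({<}g)$-cover.

*Proof.* For item 1, constant functions give $N\subseteq N[d]$, and the size is clear. Finitely many members of $N[d]$ can be represented with the same $u$ and $i$: concatenate the $u$'s, take the largest $i$, and use $\tau\subseteq N$. Given their representing functions and a formula, the function on $Z$ that chooses the least witness, when there is one, belongs to $N$. The Tarski–Vaught test now applies.

For item 2, the ranges of $b$ and $c$ are contained in $N[d]$, which gives $\ge$. Every ordinal in $N[d]\cap g$ is represented by some $F\in\mathcal F\cap N$, since values outside $g$ can be replaced by $0$. As $d$ respects $F$, we get $\le$.

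For item 3, let $y$ be a $({<}g)$-cover of $N$ and put
$$y'_i=\{h(a,c{\restriction}i'):h\in y_i\text{ is a function on }Z,\ a\in\gamma^{<\omega},\ i'\le i\}.$$
These sets increase, have size at most $\gamma$, and cover $N[d]$. The sequence $y'{\restriction}i$ is definable from $y{\restriction}i$, $c{\restriction}i$, $\gamma$ and $Z$, so it belongs to $N[d]$. ∎

The new cover does not mention $b$. This is why the cofinalities inside a level are unrestricted.

Now suppose that $\mu\in K$ and $\mu<\min(L\cup\{g\})$. By Lemma 2.2, $(*)_\mu$ applies to $\{A_F:F\in\mathcal F\}$. Fix witnesses $R$ and $\dot U$, and put
$$E=\{(r,A)\in R\times\mathcal P(\Omega):r\Vdash\check A\in\dot U\}.$$

**Lemma 2.4.** Suppose that $N\prec\mathfrak A$, $|N|=\rho$, and $(\rho+1)\cup L\cup\{\mu,\gamma,g,\Omega,R,E\}\subseteq N$. If $N$ has a $({<}\mu)$-cover, then some datum $d$ respects every $F\in\mathcal F\cap N$ and satisfies
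$$N[d]\cap\mu=N\cap\mu.$$

*Proof.* For $F\in\mathcal F$, $u\in\rho^{<\omega}$ and $i<\tau$, define $\pi_{F,u,i}:\Omega\to\mu+1$ by
$$\pi_{F,u,i}(b,c)=\min\{F(b\circ u,c{\restriction}i),\mu\}.$$
It is forced that exactly one fibre of this function belongs to $\dot U$. Say that a condition *decides* $(F,u,i)$ if it determines which one.

Let $y$ be a $({<}\mu)$-cover of $N$. Recursively for $\iota<\tau$, let $r_\iota$ be the first condition, in the well-order of $\mathfrak A$, that extends all earlier ones and decides every $(F,u,i)$ with $F\in\mathcal F\cap y_\iota$. It exists because there are fewer than $\mu$ such triples and $R$ is $\mu$-closed. The recursion up to $\iota$ is definable from $y{\restriction}(\iota+1)$ and parameters in $N$. Hence $r_\iota\in N$.

Let $F\in\mathcal F\cap N$, and choose $\iota$ with $F\in y_\iota$. For every $u$ and $i$, the value $t(F,u,i)\le\mu$ decided by $r_\iota$ belongs to $N$, because $r_\iota,F,u,i\in N$.

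Since $\tau<\mu$, the $r_\iota$ have a lower bound. It forces all the sets
$$A_F,\qquad \pi_{F,u,i}^{-1}\{t(F,u,i)\}\qquad(F\in\mathcal F\cap N,\ u\in\rho^{<\omega},\ i<\tau)$$
into $\dot U$. This is a ground model family of size at most $\rho$. Its intersection is therefore forced into $\dot U$, and so is nonempty. Choose $d=(b,c)$ in it.

Every $\alpha\in N[d]\cap\mu$ has the form $F(b\circ u,c{\restriction}i)$ with $F\in\mathcal F\cap N$. Then $\alpha=t(F,u,i)\in N$. ∎

### Proof of Theorem 2.1

We prove by induction on order type that the sequence is mutually stationary on every interval $I$ of $K$. The empty interval is trivial.

**Case 1: $I$ has a largest element $\nu$.** Given $\mathfrak A$, stationarity of $S_\nu$ yields $Q\prec\mathfrak A$ with $I\subseteq Q$ and $Q\cap\nu=\delta\in S_\nu$. Let $c:\rho\to\delta$ have cofinal range. By induction, choose $N\prec\mathfrak A$ containing $I\cup\{\rho,c\}$ and having the required suprema on $I\setminus\{\nu\}$.

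The intersection $N[\rho]\cap Q$ is elementary, since $\mathfrak A$ has definable Skolem functions. Its supremum at $\nu$ is $\delta$. Its other suprema on $I$ are those of $N$, by (1) and because $I\setminus\{\nu\}\subseteq\delta\subseteq Q$.

**Case 2: $I$ has no largest element.** Then $I$ is closed under cardinal successor. Only finitely many cofinalities occur, so there are a single $\tau$ and an increasing sequence $\langle g_k:k<\omega\rangle$, cofinal in $I$, with
$$g_k=\gamma_k^+,\qquad\gamma_k\in I,\qquad\tau_{g_k}=\tau.$$
Put $L_0=I\cap g_0$ and $L_{k+1}=I\cap(g_k,g_{k+1})$. These intervals have smaller order type than $I$. By induction, each $(L_k,g_k)$ is a level. For level $k+1$, fix $R$ and $E$ as above, using $\mu=g_k$. Take $\theta$ large enough for all these objects, and let $\mathfrak A$ be given.

Build an increasing chain $\langle y_i:i<\tau\rangle$ of elementary substructures of size $\rho$ with $y{\restriction}i\in y_i$. Arrange that $y_0$ includes $(\rho+1)\cup I$ and contains the parameters of all the levels. The union $N$ of this chain has a $({<}g_0)$-cover.

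By Lemma 2.2 with $\mu=\rho$, some datum $d_0$ for level $0$ respects all the relevant functions in $N$. Let $N_0=N[d_0]$. By Lemma 2.3, $N_0$ has the required suprema on $L_0\cup\{g_0\}$ and has a $({<}g_0)$-cover.

Suppose that $N_k$ has been defined and has a $({<}g_k)$-cover. Apply Lemmas 2.4 and 2.3 to level $k+1$. We obtain $N_{k+1}\supseteq N_k$, elementary and of size $\rho$, such that:

- $N_{k+1}\cap g_k=N_k\cap g_k$;
- $N_{k+1}$ has the required suprema on $L_{k+1}\cup\{g_{k+1}\}$;
- $N_{k+1}$ has a $({<}g_{k+1})$-cover.

The union $N_\omega=\bigcup_kN_k$ is elementary, and $N_\omega\cap g_k=N_k\cap g_k$ for every $k$. Thus $\chi_{N_\omega}(\nu)\in S_\nu$ for all $\nu\in I$. ∎

## 3. Proof of Theorem A

We verify $(*)_\mu$ after the standard iterated Lévy collapse of supercompact cardinals.

For part 1, let $\langle\kappa_\alpha:\alpha<\omega\rangle$ be an increasing sequence of supercompact cardinals. For part 2, let $\langle\kappa_\alpha:\alpha\in\mathrm{Ord}\rangle$ enumerate all of them. In that case assume that no inaccessible is a limit of supercompacts, by cutting the universe at the least such inaccessible if necessary.

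Force with the full support iteration of $\mathrm{Col}(\mu_\alpha,{<}\kappa_\alpha)$. Here $\mu_0=\omega$ and $\mu_{\alpha+1}=\kappa_\alpha$. At a limit stage, $\mu_\alpha$ is the current successor of $\sup_{\beta<\alpha}\kappa_\beta$.

The first $\alpha$ stages have size less than $\kappa_\alpha$, and the remaining iteration is $\mu_\alpha$-directed closed. In particular, the class iteration preserves ZFC. The infinite regular cardinals of the extension, below $\aleph_\omega$ in part 1, are exactly the $\mu_\alpha$. Stage $\alpha$ forces $\mu_\alpha^{<\mu_\alpha}=\mu_\alpha$, and later stages preserve this. In part 2 this gives GCH.

**Lemma 3.1.** The extension satisfies $(*)_\mu$ for every $\mu=\mu_\alpha$ with $\alpha>0$.

*Proof.* Let $\Omega$ and $\mathcal A$ be given. We may assume that $\Omega$ is an ordinal.

In part 2, first pass to an initial segment of the iteration whose tail is $(2^{|\Omega|+\mu})^+$-closed. This intermediate model contains $\mathcal P(\Omega)$, $\mathcal A$, and all $\mu$-sequences from $\mathcal P(\Omega)$. A witness $(R,\dot U)$ found there remains a witness in the final model.

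In both parts we may therefore work in a model $V_0[G][H]$ of the following form. The cardinal $\kappa=\kappa_\alpha$ is supercompact in $V_0$, the extension by the first $\alpha$ stages. The filter $G$ is generic for $\mathrm{Col}(\mu,{<}\kappa)$, and $H$ is generic for a $\kappa$-directed closed set forcing $T$.

Let $j:V_0\to M$ be a $\Lambda$-supercompactness embedding with critical point $\kappa$, where $\Lambda$ exceeds $|\mathcal A|$ and the hereditary size of a name for $T$. By the absorption theorem for Lévy collapses [4, §14], applied in $M[G]$,
$$T\times\mathrm{Col}(\mu,{<}j(\kappa))\ \simeq\ \mathrm{Col}(\mu,[\kappa,j(\kappa))).$$
So forcing with $\mathrm{Col}(\mu,{<}j(\kappa))$ over $V_0[G][H]$ produces a model $V_0[G^*]$, where $G^*\supseteq G$ is generic for $j(\mathrm{Col}(\mu,{<}\kappa))$ and $H\in M[G^*]$. Lift $j$ to $V_0[G]\to M[G^*]$.

The directed set $j''H$ belongs to $M[G^*]$ and has size less than $j(\kappa)$ there. It therefore has a lower bound in $j(T)$. Force below this bound and lift again, to
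$$j:V_0[G][H]\to M^*.$$
The model $M[G^*]$ is closed under sequences of length less than $\mu$ in $V_0[G^*]$, since $G^*$ adds no such sequences of ordinals to $V_0$. Hence the two-step forcing $R$ just used is $\mu$-closed.

Since $j''\Lambda\in M$, the set $j''\mathcal A$ belongs to $M^*$. It has size at most $\mu=j(\mu)$ there. By elementarity it has a common point $d^*$. Put
$$U=\{A\in\mathcal P(\Omega)^{V_0[G][H]}:d^*\in j(A)\}.$$
This ultrafilter contains $\mathcal A$. It has the required completeness because the critical point is $\kappa>\mu$. ∎

To finish, shrink each given stationary set to a single cofinality. For part 1, apply Theorem 2.1 with $\rho=\omega_m$ and $K=\{\omega_n:n>m\}$. For part 2, let $\rho$ be the largest cofinality that occurs. Close $K$ under cardinal successor, assign $\nu\cap\mathrm{cof}(\omega)$ to each new cardinal $\nu$, and apply Theorem 2.1. This proves Theorem A. ∎

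## 4. Proof of Theorem B

Put $\theta=\kappa^{+m}$. Let $V_0$ be the extension by Laver's preparation [8]. Let $V=V_0[g]$, where $g:\theta\times\kappa\to V_\kappa$ is added by partial functions of size less than $\kappa$. In $V$, the cardinal $\kappa$ is supercompact and $2^\kappa=\theta$.

Fix in $V$ a $\kappa^{+\omega+1}$-supercompactness embedding $j:V\to M$, and put $W=j(V_\kappa)$. Call $H\subseteq W$ *closed* if ${}^\kappa H\subseteq H$ and $H$ is closed under $j(F)$ for every $F:V_\kappa\to V_\kappa$ in $V$. For $m\le i<\omega$, the closure of a set of size $\kappa^{+i}$ has size $\kappa^{+i}$.

### A measure for each level

The first lemma uses Woodin's method of altering a generic; see [4].

**Lemma 4.1.** If $H$ is closed and $|H|=\theta$, then there is an elementary $j':V\to M$, definable in $V$ and agreeing with $j$ on $V_0$, such that
$$H=\{j'(f)(\kappa):f:\kappa\to V_\kappa\}.$$

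*Proof.* Write $M=M_0[j(g)]$, where $j{\restriction}V_0:V_0\to M_0$. Let $e:\theta\to H$ be onto. Alter $j(g)$ by giving it the value $e(\xi)$ at $(j(\xi),\kappa)$, for every $\xi<\theta$.

This alteration has size $\theta$ and belongs to $M$. It belongs to $M_0$ because the forcing adding $j(g)$ is $j(\kappa)$-closed there. So the altered function is still $M_0$-generic and generates $M$. It extends $j(p)$ for every condition $p\subseteq g$. Thus $j{\restriction}V_0$ lifts to an embedding $j'$ sending $g$ to the altered function. The functions $g(\xi,\cdot)$ show that every member of $H$ has the required form.

Conversely, let $f:\kappa\to V_\kappa$. By the $\kappa^+$-chain condition, $f$ has a name $\dot f$, forced to be such a function, that uses only coordinates from an injective sequence $\langle\xi_i:i<\kappa\rangle\in V_0$. For $\alpha<\kappa$ and $s:\alpha\to V_\kappa$, let $F(s)$ be the value of $\dot f(\alpha)$ after $g(\xi_i,\alpha)$ is changed to $s(i)$ for all $i<\alpha$. Let $F$ be $\emptyset$ on other arguments. Then
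$$j'(f)(\kappa)=j(F)(\langle e(\xi_i):i<\kappa\rangle)\in H.\qquad∎$$

**Lemma 4.2.** Let $m<r<\omega$, and let $v:\{1,\dots,r+1\}\to\{1,\dots,m\}$ satisfy $v(i)=i$ for $i\le m$. There are a normal measure $U$ on $\kappa$ and a family $\mathcal K\subseteq\prod_{\omega\le\alpha<\kappa}\mathrm{Col}(\alpha^{+r},{<}\kappa)$ such that:

- **(a)** $\mathrm{cf}(\prod_\alpha\alpha^{+i}/U)=\kappa^{+v(i)}$ for $1\le i\le r$, and $\mathrm{cf}({}^\kappa\kappa/U)=\kappa^{+v(r+1)}$;
- **(b)** any at most $\kappa$ members of $\mathcal K$ have a lower bound modulo $U$ in $\mathcal K$;
- **(c)** given dense open sets $D_\alpha\subseteq\mathrm{Col}(\alpha^{+r},{<}\kappa)$, some $h\in\mathcal K$ satisfies $h(\alpha)\in D_\alpha$ for $U$-almost all $\alpha$.

*Proof.* Put $\mu=\kappa^{+r}$ and $C=\mathrm{Col}(\mu,{<}j(\kappa))^M$. We prescribe the cofinalities from the top down.

*At $j(\kappa)$.* This ordinal is inaccessible in $M$ and has cofinality greater than $\theta$ in $V$. So there is $\delta\in(\mu,j(\kappa))$ of cofinality $\kappa^{+v(r+1)}$ such that $V_\delta^M$ is closed. Fix a cofinal set $D\subseteq\delta$ of size at most $\theta$.

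*At $\mu$.* For $\xi<\kappa^{+v(r)}$, build increasing closed sets $X_\xi\subseteq V_\delta^M$ of size $\kappa^{+(r-1)}$ and decreasing conditions $p_\xi\in\mathrm{Col}(\mu,{<}\delta)$ such that:

- $\kappa^{+(r-1)}\cup D\subseteq X_0$;
- $p_\xi$ extends a member of every maximal antichain of $C$ that belongs to $X_\xi$;
- $X_{\xi+1}$ contains $\chi_{X_\xi}(\mu)$ and all $p_\xi{\restriction}\beta$ for $\beta\in D$.

Here $p{\restriction}\beta$ is the part of $p$ in $\mathrm{Col}(\mu,{<}\beta)$. The construction is possible because the collapse is $\mu$-closed and each step concerns fewer than $\mu$ antichains, all contained in $\mathrm{Col}(\mu,{<}\delta)$.

The union $H_r$ of the $X_\xi$ is closed, since the chain has cofinality greater than $\kappa$. Let $B_r\subseteq H_r$ consist of the members of $D$, the ordinals $\chi_{X_\xi}(\mu)$, and the conditions $p_\xi{\restriction}\beta$. Then $|B_r|\le\theta$.

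*Below $\mu$.* For $i=r-1,\dots,m+1$, suppose that $H_{i+1}\supseteq\kappa^{+i}\cup B_{i+1}$ is given. Build an increasing chain, of length $\kappa^{+v(i)}$, of closed subsets of $H_{i+1}$ of size $\kappa^{+(i-1)}$. Require each to include $\kappa^{+(i-1)}\cup B_{i+1}$ and to contain the suprema of its predecessors at $\kappa^{+i}$. Let $H_i$ be the union, and obtain $B_i$ by adding these suprema to $B_{i+1}$.

Put $H=H_{m+1}$. It is closed, has size $\theta$, and includes $\theta$. For $m<i\le r$ we have $B_i\subseteq H\subseteq H_i$. Hence $H\cap\kappa^{+i}$ has cofinality $\kappa^{+v(i)}$ for all $1\le i\le r$. Also $H\cap j(\kappa)$ is cofinal in $\delta$.

Take $j'$ from Lemma 4.1 and let $U=\{A\subseteq\kappa:\kappa\in j'(A)\}$. The map $[f]_U\mapsto j'(f)(\kappa)$ identifies the ultraproducts in (a) with $H\cap\kappa^{+i}$ and $H\cap j(\kappa)$. This proves (a).

Put $h\in\mathcal K$ if some $p_\xi$ extends $j'(h)(\kappa)$. Each $p_\xi{\restriction}\beta$ with $\beta\in D$ belongs to $H$, so it is represented by a member of $\mathcal K$. Both $\delta$ and $\kappa^{+v(r)}$ have cofinality greater than $\kappa$, which gives (b).

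For (c), choose maximal antichains $A(\alpha)\subseteq D_\alpha$. They belong to $V_\kappa$ by the $\kappa$-chain condition. Then $j'(A)(\kappa)\in H$ is a maximal antichain of $C$. Some $p_\xi{\restriction}\beta$ extends one of its members, and a function representing this condition is as required. ∎

### Joining the levels

We use Prikry forcing with interleaved collapses, following Magidor [11] and Woodin's use of guiding generics; see [5].

Choose $1\le n_0<n_1<\cdots$ such that
$$w(n_k+i)=i\quad(1\le i\le m),\qquad r_k:=n_{k+1}-n_k-1>m.$$
Apply Lemma 4.2 to $r_k$ and $v(i)=w(n_k+i)$, obtaining $U_k$ and $\mathcal K_k$.

A *stem* of length $l$ is a sequence $s=(q_0,\alpha_0,q_1,\dots,\alpha_{l-1},q_l)$ such that:

- the $\alpha_k$ are increasing inaccessibles below $\kappa$;
- $q_0\in\mathrm{Col}(\omega_{n_0-1},{<}\kappa)$ and $q_{k+1}\in\mathrm{Col}(\alpha_k^{+r_k},{<}\kappa)$;
- $q_k\in V_{\alpha_k}$ for $k<l$.

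A *tail* is a sequence $u=\langle A_k,h_k:k<\omega\rangle$, where $A_k\in U_k$ consists of inaccessibles and $h_k\in\mathcal K_k$. Conditions are pairs $(s,u)$. For stems of lengths $l'\ge l$, put $(s',u')\le(s,u)$ if:

- $\alpha'_k=\alpha_k$ for $k<l$, and $q'_k\le q_k$ for $k\le l$;
- $\alpha'_k\in A_k$ and $q'_{k+1}\le h_k(\alpha'_k)$ for $l\le k<l'$;
- whenever $k\ge l'$, $\alpha\in A'_k$ and $s'\in V_\alpha$, we have $\alpha\in A_k$ and $h'_k(\alpha)\le h_k(\alpha)$.

By (b), fewer than $\kappa$ tails have a common refinement. By (b) and normality, given a tail $u^s$ for each stem $s$, there is one tail $u$ with $(s,u)\le(s,u^s)$ for all $s$. We call this *diagonalizing*.

Conditions with the same stem are compatible. So the forcing is $\kappa^+$-c.c. It has size $\theta$, and therefore preserves $2^\kappa=\theta$ as well as cofinalities above $\kappa$.

Given a name $\dot\xi$ for an ordinal, say that a stem $s$ *has value* $\xi$ if some $(s,u)$ forces $\dot\xi=\xi$. A stem has at most one value, and keeps it when its collapse conditions are strengthened.

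**Lemma 4.3.** There is a tail $u$ such that, for every stem $s$ of any length $l$:

1. If $s$ has value $\xi$, then $(s,u)\Vdash\dot\xi=\xi$.
2. Suppose that $\alpha\in A_l$, $s\in V_\alpha$, $q\le h_l(\alpha)$, and $s^\frown(\alpha,q)$ has value $\xi$. Then $s^\frown(\alpha,h_l(\alpha))$ has value $\xi$. If moreover $\xi<\alpha$, then $s$ has value $\xi$.

These properties persist when $u$ is refined.

*Proof.* Diagonalizing gives a tail that satisfies item 1.

Fix $s$. For each inaccessible $\alpha$ with $s\in V_\alpha$, consider the set of $q$ such that either $s^\frown(\alpha,q)$ has a value, or no $s^\frown(\alpha,q')$ with $q'\le q$ has one. This set is dense open. By (c), some $h^s\in\mathcal K_l$ meets these sets for all $\alpha$ in some $A^s\in U_l$. By normality, shrink $A^s$ so that one of the following holds:

- all the stems $s^\frown(\alpha,h^s(\alpha))$, for $\alpha\in A^s$, have the same value;
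- none of them has a value below its own $\alpha$.

Diagonalize these choices, and refine by the tail already chosen, to obtain $u$.

Under the hypothesis of item 2, we have $q\le h_l(\alpha)\le h^s(\alpha)$. So $s^\frown(\alpha,h^s(\alpha))$ has a value, which must be $\xi$. This gives the first assertion.

If $\xi<\alpha$, the first alternative holds. Every extension of $(s,u)$ with a longer stem extends some $(s^\frown(\alpha',h^s(\alpha')),u)$ with $\alpha'\in A^s$. By item 1, it forces $\dot\xi=\xi$. Hence $(s,u)$ does too.

Persistence follows because values are kept under strengthening. ∎

Let $\mathcal G$ be generic. It yields points $\alpha_k$ and filters $G_k$ on the successive collapses, with $G_k$ collapsing below $\alpha_k$. By density, each $G_0\times\dots\times G_l$ is generic for the corresponding finite product. Also, for every ground model sequence of sets $A_k\in U_k$, we have $\alpha_k\in A_k$ eventually.

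Call a stem *generic* if its points are the first $\alpha_k$'s and its collapse conditions belong to the $G_k$. Suppose that $(s,u)\in\mathcal G$, where $u$ is as in Lemma 4.3, and that $l$ is at least the length of $s$. Then:

> **(†)** The value of any generic stem of length $l$, if it has one, is $\dot\xi^{\mathcal G}$. If $\dot\xi^{\mathcal G}<\alpha_l$, then some generic stem $t$ of length $l$ with $(t,u)\le(s,u)$ has a value.

The first assertion follows from item 1. For the second, take a longer condition in $\mathcal G$ below $(s,u)$ that decides $\dot\xi$, and remove its last points one at a time using item 2.

### The cardinals

Apply (†), with one common tail, to the fewer than $\kappa$ bits of a name for a bounded subset of $\kappa$. It follows that every bounded subset of $\kappa$ belongs to some $V[G_0\times\dots\times G_l]$.

By the usual closure and chain conditions of Lévy collapses, the infinite cardinals below $\kappa$ are therefore $\omega_0,\dots,\omega_{n_0-1}$ and
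$$\aleph_{n_k+i}=(\alpha_k^{+i})^V\qquad(k<\omega,\ 0\le i\le r_k).$$
Thus $\kappa=\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}=\aleph_{\omega+m}$.

### The scales

Write each $n>n_0$ uniquely as $n_k+i$ with $1\le i\le r_k+1$. Put $\varphi_n(\alpha)=\alpha^{+i}$ if $i\le r_k$, and $\varphi_n(\alpha)=\kappa$ otherwise. By (a), there is in $V$ an increasing cofinal sequence $\langle f^n_\zeta:\zeta<\kappa^{+w(n)}\rangle$ in $\prod_\alpha\varphi_n(\alpha)/U_k$.

Fix $t$ with $1\le t\le m$. For $\zeta<\kappa^{+t}$ and $w(n)=t$, define
$$z_\zeta(n)=f^n_\zeta(\alpha_k).$$
For all but finitely many $n$ this is below $\aleph_n$. In the case $i=r_k+1$, use the fact that $U_{k+1}$-almost every ordinal is closed under $f^n_\zeta$. Reset the finitely many exceptions to $0$. Since the $\alpha_k$ eventually enter any ground model sequence of measure one sets, the $z_\zeta$ increase modulo finite.

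To see that they are cofinal, let $\dot z$ name a member of $\prod_{w(n)=t}\aleph_n$. By density, some $(s,u)\in\mathcal G$ satisfies Lemma 4.3 for all the names $\dot z(n)$.

In $V$, for $\alpha\in A_k$, consider the values for $\dot z(n)$ of the stems $s'^\frown(\alpha,h_k(\alpha))$, where $s'\in V_\alpha$ has length $k$. There are at most $\alpha$ such values. So those below $\varphi_n(\alpha)$ have a strict bound $f_n(\alpha)<\varphi_n(\alpha)$.

By (†) with $l=k+1$, followed by the first assertion of Lemma 4.3(2), we have $\dot z^{\mathcal G}(n)<f_n(\alpha_k)$ for all large $n$. Choose one $\zeta<\kappa^{+t}$ such that $f_n<f^n_\zeta$ modulo the corresponding $U_k$ for all these countably many $n$. Then $z_\zeta$ eventually dominates $\dot z^{\mathcal G}$.

Thus $\langle z_\zeta:\zeta<\kappa^{+t}\rangle$ is a scale of length $\aleph_{\omega+t}$ in $\prod_{w(n)=t}\aleph_n$. This proves Theorem B. ∎
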